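\documentclass{article}

\usepackage{amsfonts,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\newcommand{\ft}{\mathfrak t}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}

\begin{document}
\title{Joint diffusion of two Lorentz disks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Two hard disks of fixed size move among periodic convex scatterers in the plane, and collide with the scatterers and with each other. Their joint diffusive limit is expected to be a mixture of Gaussian processes. We prove convergence to a mixture of pairs of independent Brownian motions for every absolutely continuous initial law carried by a certain invariant set. Among the states with the disks at distance at most $R$, this set misses only a fraction $O(R^{-c})$. If the flow is ergodic, which we do not prove, the set has full measure and the mixing law is explicit. The proof rests on local time estimates and on a stability property of semi-dispersing billiards under small kicks.
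\end{abstract}

\textbf{
A single disk in a periodic array of convex scatterers diffuses, at a rate proportional to its speed. Two such disks exchange energy whenever they meet. In the plane they meet again and again, yet at a typical late time they are in the middle of one long separation, which began comparatively early. On the diffusive scale one should therefore see two independent Brownian motions with a random, frozen partition of the energy. We derive this picture from the mechanical equations of motion, outside a set of initial states whose density vanishes as the initial distance grows.
}

\section{Introduction}

The periodic Lorentz process with finite horizon converges to Brownian motion \cite{BS,BSC}, and so does a planar Lorentz process in which finitely many scatterers are changed \cite{DSV1,DSV2}. See \cite{DL} for recent work on one-particle dispersing billiards. Much less is known for interacting particles. The available results for two particles concern regimes with a small parameter, such as a large mass ratio \cite{CD} or a small radius \cite{DN}.

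Pajor-Gyulai and Sz\'asz \cite{PS} considered two Lorentz disks in the plane. They replaced the mechanics by a stochastic model, proved that its diffusive limit is a mixture of Gaussian laws, and stated the expectation that the mechanical model behaves in the same way. That model is a four-dimensional semi-dispersing billiard with an infinite invariant measure. To our knowledge no diffusive limit has been obtained for it. It is the subject of this paper.

The disks have equal masses and diameter $d>0$. Let $O_i$ be the set of positions of the center at which a disk meets the $i$-th scatterer. We assume that the $O_i$ form a locally finite, $\mathbb Z^2$-periodic family of disjoint compact convex sets, whose boundaries are $C^3$ and have positive curvature. We also assume {\it finite horizon}: the segments in $\mathcal D=\mathbb R^2\setminus\bigcup_i\operatorname{int}O_i$ have bounded length. The {\it phase space} is
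\[
\cM=\{(q_1,q_2,v_1,v_2):\ q_1,q_2\in\mathcal D,\ |q_1-q_2|\ge d,\ |v_1|^2+|v_2|^2=1\}/\mathbb Z^2,
\]
where $\mathbb Z^2$ translates both disks simultaneously. All collisions are elastic. Thus $q=(q_1,q_2)$ performs a billiard motion in $\mathbb R^4$ outside the convex cylinders $O_i\times\mathbb R^2$, $\mathbb R^2\times O_i$ and $\{|q_1-q_2|<d\}$. We call their boundaries {\it walls}. The flow $\Phi^t$ is defined almost everywhere and preserves the Liouville measure $m_1$. The rescaled trajectory is
\[
{\bf W}_n(u)=\frac{q(nu)-q(0)}{\sqrt n},\qquad u\in[0,1].
\]

Next we define the limit. Let $\Sigma$ be the limiting covariance matrix of a single disk of unit speed. Take planar Brownian motions $\mathfrak B_1,\mathfrak B_2$ with covariance $\Sigma$ and an angle $\Theta\in[0,\pi/2]$ with law $\nu$, all three independent. Put
\[
\mathfrak B^\nu=\big(\sqrt{\cos\Theta}\,\mathfrak B_1,\ \sqrt{\sin\Theta}\,\mathfrak B_2\big).
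\]
Here $\cos\Theta$ and $\sin\Theta$ play the role of the two speeds.

\begin{Remark}
The two components of $\mathfrak B^\nu$ are uncorrelated. They are independent only if $\nu$ is a point mass, since the quadratic variation of either one determines $\Theta$.
\end{Remark}

Our main result is the following.

\begin{Theorem}\label{main}
There are a flow-invariant set $E\subset\cM$ and a flow-invariant measurable family $(\nu_x)_{x\in E}$ of probability measures on $[0,\pi/2]$ with these properties.
\begin{enumerate}
\item For some $c>0$,
\[
m_1\big(\{|q_1-q_2|\le R\}\setminus E\big)=O(R^{2-c}),
\]
whereas $m_1(\{|q_1-q_2|\le R\})$ is of order $R^2$.
\item If the initial law $\bf P$ is absolutely continuous with respect to $m_1$ and ${\bf P}(E)=1$, then ${\bf W}_n$ converges weakly in $C([0,1],\mathbb R^4)$ to $\mathfrak B^\nu$, where $\nu=\int\nu_x\,d{\bf P}(x)$.
\item If the flow is ergodic, then $E$ has full measure and, for almost every $x$,
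\[
\nu_x(d\theta)=\tfrac32(\cos\theta+\sin\theta)\cos\theta\sin\theta\,d\theta .
\]
\end{enumerate}
\end{Theorem}

Statements 1 and 2 are unconditional. They fall short of the full conjecture in two respects: we do not show that the complement of $E$ is null, and we do not identify $\nu_x$. By statement 3, both would follow from ergodicity of the two-disk flow, which we leave open. No rate of mixing would be needed.

The guiding idea comes from N\'andori and Sz\'asz \cite{NS}. They study a Lorentz particle that meets a wall with a small hole, and treat crossing the hole as a rare event running on the clock of the local time at the wall. Its intensity is a small probability times the increment of the local time, and these rare events determine the limit process. For us the clock is the local time of $q_1-q_2$ near contact. The rare event is an escape to distance $R\approx\sqrt n$, whose intensity is of order $1/\log R$. The first escape occurs at a time $o(n)$ and lasts beyond time $n$, so the speeds at that escape determine the limit. Its intensity is proportional to the relative diffusivity $|v_1|+|v_2|$. This explains the factor $\cos\theta+\sin\theta$ in statement 3; the remaining factor is the equilibrium density.

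In \cite{NS} the holes are placed at random, which supplies a second source of randomness. Our system has none, so we insert one. We give the orbit a polynomially small random kick and show that the law of the coarse-grained orbit hardly changes. After the kick the two disks are independent until they next meet, and one-particle estimates apply. Convexity of the walls is essential here. If the disks simply reversed their velocities on contact, volume would still be preserved, but an orbit with two contacts would be periodic.

The proof of the kick estimate uses Sinai's monotonicity of $\delta q\cdot\delta v$ (see \cite{LW}). It combines this with shadowing and integration by parts, devices familiar from linear response theory and Malliavin calculus. The use of test functions follows the martingale method, applied to Lorentz processes in \cite{DSV2}.

Section 2 contains the kick estimate and the local time estimates. Theorem \ref{main} is proved in Section 3.

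\section{Estimates for one disk and for two disks}

Constants $C,c>0$ depend only on the table and on $d$, unless stated otherwise.

We first recall what is known about one disk. Let $\mathcal F$ be its collision map on $\mathcal D/\mathbb Z^2$ and $\mu$ the usual invariant probability. Let $\ft$ be the length of the next flight and $\bar\ft$ its mean. Let $\kappa\in\mathbb Z^2$ be the difference between the cells of the next scatterer and the present one. The process $S_k=\sum_{i<k}\kappa\circ\mathcal F^i$ is always considered under $\mu$.

\begin{Proposition}\label{known}
\begin{enumerate}
\item[(a)] $\mathbb ES_k=0$ and $\mathbb E\,S_k\otimes S_k=k\bar\ft\,\Sigma+O(1)$, with $\Sigma$ positive definite. The process $n^{-1/2}S_{\lfloor nu/\bar\ft\rfloor}$ converges weakly to Brownian motion with covariance $\Sigma$.
\item[(b)] Let $p$ have $\frac12$-H\"older norm at most $\Lambda$ on each continuity domain of $\mathcal F$. Let $g$ be a function of $(\kappa\circ\mathcal F^i)_{i\ge0}$ with $|g|\le1$. Then
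\[
\Big|\int p\cdot g\circ\mathcal F^n\,d\mu-\int p\,d\mu\int g\,d\mu\Big|\le C\Lambda e^{-cn}.
\]
\item[(c)] For $\varphi=\kappa$ or $\varphi=\ft-\bar\ft$, and $1\le y\le n^{1/7}$,
\[
\mu\Big(\Big|\sum_{i<n}\varphi\circ\mathcal F^i\Big|>y\sqrt n\Big)\le Ce^{-cy^2}.
\]
\end{enumerate}
\end{Proposition}

For (a) see \cite{BS,BSC} and \cite[Chapter 7]{CM}. Statement (b) is the correlation bound given by the coupling lemma \cite[Chapter 7]{CM}, \cite{St}, applied to a function $g$ that is constant on stable manifolds. For (c) see \cite[Appendix A]{CD} and \cite{DSV1}. By (c) and a union bound, a disk in equilibrium with speed at most $3$ satisfies
\begin{equation}\label{LD}
Prob\Big(\max_{|u|\le t}|q(u)-q(0)|>y\sqrt t\Big)\le Cte^{-cy^2},\qquad 1\le y\le t^{1/20}.
\end{equation}

\begin{Lemma}\label{couple}
Let $\ell$ be large. Start a disk of unit speed from a probability density on the unit tangent bundle of $\mathcal D/\mathbb Z^2$, whose supremum and Lipschitz constant are at most $\Lambda\le\exp(\ell^{1/200})$. Its path can be coupled with a copy of $(S_k)$ so that, with probability at least $1-\exp(-\ell^{1/200})$,
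\[
\sup_{u\le3\ell}\big|q(u)-q(0)-S_{\lfloor u/\bar\ft\rfloor}\big|\le\ell^{0.27}.
\]
\end{Lemma}

\begin{proof}
The density of the last collision before time $0$ is obtained by integrating the given density along flights. Since $\ft$ is $\frac12$-H\"older on each continuity domain, Proposition \ref{known}(b) applies to it with constant $C\Lambda$. Hence, from the $\lceil\ell^{0.1}\rceil$-th collision on, the lattice increments can be made equal to those of $S$, except with probability $C\Lambda\exp(-c\ell^{0.1})$.

By Proposition \ref{known}(c), the following hold for the first $C\ell$ collisions, except with probability $C\Lambda\ell^2\exp(-c\ell^{0.01})$. All partial sums of $\ft-\bar\ft$ are at most $\ell^{0.51}$ in modulus. All sums of $\kappa$ over at most $C\ell^{0.51}$ consecutive collisions are at most $\ell^{0.26}$ in modulus. By the first property, the number of collisions up to time $u$ is $u/\bar\ft+O(\ell^{0.51})$. The second then gives the claim.
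\end{proof}

We turn to two disks. Multiplying $v=(v_1,v_2)$ by a constant only changes the time scale, and it is convenient to let the energy vary. Fix a smooth $\varrho:\mathbb R\to[0,1]$ which is positive exactly on $(1,2)$. Until we return to $\cM$, we work with the invariant measure $m=\varrho(|v|)\,dq\,dv$ on the phase space modulo $\mathbb Z^2$. Write $x_t=\Phi^tx$ and
\[
s=(s_1,s_2)=(|v_1|,|v_2|),\qquad z=\Sigma^{-1/2}(q_1-q_2),
\]
\[
\|x\|=\big|\Sigma^{-1/2}(\lfloor q_1\rfloor-\lfloor q_2\rfloor)\big|,\qquad U_\rho=\{\|x\|\le\rho\}.
\]
Integer parts are taken coordinatewise. Thus $\|x\|=|z|+O(1)$, and $m(U_\rho)\le C\rho^2$ for $\rho\ge1$. By {\it free motion} we mean the motion in which the disks pass through each other.

Given a large integer $T$, divide $\mathbb R^8$ into dyadic cubes of side $\varepsilon\in(T^{-30}/2,T^{-30}]$. Lift each orbit so that $q_1(0)\in[0,1)^2$, and let $\hat x_t$ be the center of the cube containing $x_t$. For integer $t$, let $\cG_t$ be the $\sigma$-algebra generated by $\hat x_0,\dots,\hat x_t$. Note that $\|x_t\|$ is $\cG_t$-measurable.

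The next statement is our main tool.

\begin{Proposition}\label{kick}
There is a constant $A\ge300$ such that the following holds for large $T$. Let $0\le t\le T$ be an integer and let $w\in\mathbb R^8$, $|w|\le T^{-A}$. Put $x^w_u=x_u$ for $u\le t$, and $x_u^w=\Phi^{u-t}(x_t+w)$ for $u>t$. If $|Y|\le1$ and $Y$ vanishes unless $\|x_0\|\le T$, then
\[
\Big|\int Y(\hat x_0,\dots,\hat x_{2T})\,dm-\int Y(\hat x^w_0,\dots,\hat x^w_{2T})\,dm\Big|\le T^{-30}.
\]
The second integrand is read as $0$ if $x_t+w$ is not a phase point.
\end{Proposition}

\begin{proof}
We call a quantity {\it polynomial} if it is bounded by a power of $T$ that does not depend on $A$. Put $\eta=T^{-200}$.

{\it Step 1: removing singularities.} Call $y=(q,v)$, with $|v|\le3$, {\it regular} if
\begin{itemize}
\item the positions of $y$ and $\Phi^\eta y$ are at distance at least $\eta^2$ from all walls;
\item at most one wall is within $10\eta$ of $q$;
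\item if there is such a wall, the component of $v$ normal to it is at least $\eta^{1/4}$ in modulus.
\end{itemize}
The unit normals of the walls have the forms $(n,0)$, $(0,n')$ and $(e,-e)/\sqrt2$, and different $O_i$ are a positive distance apart. So any two nearby walls are uniformly transversal. Therefore the non-regular points of $U_{CT}$ have Lebesgue measure at most $CT^2\eta^{5/4}$.

An orbit starting within $\eta^{10}$ of a regular point has at most one collision in time $\eta$. This collision has normal velocity at least $\eta^{1/4}/2$ and is at least $\eta^2/10$ away from both ends of the time interval. Hence $\Phi^\eta$ is $C^2$ on this neighborhood, with polynomial first and second derivatives.

Choose a smooth cutoff $\chi_0$ supported in this neighborhood and equal to $1$ at regular points. Choose another, $\chi_1$, which vanishes within $\eta$ of the faces of the cubes and equals $1$ at distance $2\eta$ or more from them. Both can be taken with polynomial gradients.

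Let $N=(2T+1)/\eta$. Consider sequences ${\bf y}=(y_0,\dots,y_N)$ in $\mathbb R^8$, where $y_i$ represents the state at time $i\eta-1$. Let $\Psi({\bf y})$ be the product of the following factors:
\begin{itemize}
\item $\chi_0(y_i)$ for all $i$, and $\chi_1(y_i)$ at all integer times;
\item $\varrho(|v(y_0)|)$, and the indicator that $q_1\in[0,1)^2$ at time $0$;
\item $Y$, evaluated at the cubes visited at times $0,\dots,2T$.
\end{itemize}
Then $\Psi$ is $C^1$ with polynomial gradient.

Define the {\it kicks} ${\bf k}=(k_i)_{i<N}$ by $k_i=y_{i+1}-\Phi^\eta y_i$. A sequence is determined by $(y_0,{\bf k})$, and this change of variables has Jacobian $1$. Put $I({\bf k})=\int\Psi\,dy_0$, with ${\bf k}$ held fixed. Let ${\bf k}_w$ have a single non-zero entry, equal to $w$, at the step ending at time $t$.

The flow and the translation by $w$ both preserve volume. So, along kicked as well as unkicked orbits, the cutoffs affect a set of measure at most
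\[
CNT^2\eta^{5/4}+CT^3\eta/\varepsilon\le T^{-40}.
\]
Outside this set $x_t$ and $x_t+w$ lie in the same cube. It therefore suffices to show that $|I({\bf k}_w)-I(0)|$ is at most a polynomial times $|w|$.

{\it Step 2: a linear boundary value problem.} Put $H({\bf y})=(q(y_0),q(y_N),{\bf k})$. We claim that on the support of $\Psi$ the square matrix $DH$ has an inverse of polynomial norm. Suppose that
\[
\delta y_{i+1}=D\Phi^\eta(y_i)\,\delta y_i+\delta k_i,\qquad \delta y_i=(\delta q_i,\delta v_i).
\]
Write $b=|\delta q_0|+|\delta q_N|+\sum_i|\delta k_i|$ and $M=\max_i|\delta y_i|$.

Within each step, follow the linearized flow $(\delta q,\delta v)$. During a flight $\frac{d}{du}\delta q=\delta v$, and so $\frac d{du}(\delta q\cdot\delta v)=|\delta v|^2$. At a collision $\delta q$ is reflected, so $|\delta q|$ does not change. The product $\delta q\cdot\delta v$ jumps by
\[
2|v\cdot n|\,\langle K\delta c,\delta c\rangle\ge0 .
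\]
Here $n$ is the normal, $K\ge0$ is the second fundamental form of the convex cylinder, and $\delta c$ is the displacement of the collision point.

Let $Q$ be the integral of $|\delta v|^2$ over all steps. Summing the changes of $\delta q\cdot\delta v$, including those caused by the $\delta k_i$, gives
\[
Q\le Cb(M+b).
\]
Each step begins with a flight of duration at least $\eta^2/10$, so $|\delta v_i|^2\le10Q/\eta^2$ for $i<N$. Also $|\delta q_i|\le b+\sqrt{N\eta Q}$ for every $i$. Finally, $|\delta y_N|$ is at most a polynomial times $|\delta y_{N-1}|+b$. Thus $M^2$ is at most a polynomial times $b(M+b)$, which proves the claim.

{\it Step 3: integration by parts.} Let $V=(DH)^{-1}(0,0,{\bf k}_w)$. The dimension and the second derivatives of $H$ are polynomial. By Step 2, $|V|$ and $|\operatorname{div}V|$ are therefore at most a polynomial times $|w|$.

The field $V$ changes ${\bf k}$ at the constant rate ${\bf k}_w$. Hence, for every smooth compactly supported function $\varphi$ of ${\bf k}$,
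\[
\int\operatorname{div}(\Psi V)\,\varphi({\bf k})\,d{\bf y}=-\int\Psi\,(\partial_{{\bf k}_w}\varphi)({\bf k})\,d{\bf y}.
\]
In the variables $(y_0,{\bf k})$ this says that
\[
\partial_{{\bf k}_w}I({\bf k})=\int\operatorname{div}(\Psi V)\,dy_0 .
\]
Both sides are continuous in ${\bf k}$, so the identity holds pointwise. On the segment from $0$ to ${\bf k}_w$, the right side is at most a polynomial times $|w|$. Choosing $A$ large finishes the proof.
\end{proof}

We shall average over a {\it random kick} $w$. It consists of two independent vectors in $\mathbb R^4$, one for each disk. Each has a fixed smooth density, rescaled to the ball of radius $T^{-A}/2$.

Suppose that $x$ is not within $T^{-A}$ of a wall, and consider the free motion from $x+w$. Given the two speeds, the disks are independent. Discard the speeds whose marginal density is below $T^{-30}$. The remaining conditional densities have polynomial suprema and Lipschitz constants. So if $\ell\ge(\log T)^{250}$, Lemma \ref{couple} gives copies $S^{(1)},S^{(2)}$ of $S$, independent of each other and of the speeds, such that
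\begin{equation}\label{free}
\sup_{u\le\ell}\big|q_i(u)-q_i(0)-S^{(i)}_{\lfloor s_iu/\bar\ft\rfloor}\big|\le\ell^{0.27},\qquad i=1,2,
\end{equation}
except with probability $CT^{-30}$.

Now we introduce the local times. Fix a smooth function $\beta$ with $\beta=0$ on $(-\infty,0]$, $\beta=1$ on $[2,\infty)$ and $\beta'>0$ on $(0,2)$. For a large integer $a$, put
\[
\psi_a(z)=\frac{\beta'(\log|z|-a)}{|z|^2},\qquad g_a(z)=\int_a^{a+1}\beta(\log|z|-b)\,db .
\]
Then $\Delta g_a=\psi_a-\psi_{a+1}$. Moreover $g_a=0$ for $|z|\le e^a$, $g_a=1$ for $|z|\ge e^{a+3}$, and $|\nabla^jg_a|\le Ce^{-ja}$ for $j\le3$.

Let $f$ be a function of the speeds, with supremum norm and Lipschitz constant at most $1$. Define
\[
L_a^f=\tfrac12(s_1+s_2)f(s)\psi_a(z),\qquad G_a=f(s)g_a(z).
\]
The sums $\sum_tL_a^f(x_t)$ are the {\it local times at level $a$}, weighted by $f$. Note that $\int|L_a^f|\,dm\le C$. With $r=e^a$ and $\ell=\lfloor r^{3/2}\rfloor$, let
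\[
D_a=\frac{G_a\circ\Phi^\ell-G_a}{\ell}-(L_a^f-L_{a+1}^f),\qquad \mathcal A_a=\{r/2\le\|x\|\le30r\}.
\]

\begin{Lemma}\label{step}
Let $T$ be large and $(\log T)^{200}\le r\le T^{1/2}$.
\begin{enumerate}
\item[(a)] There is a set $\mathcal B_a$ with $m(\mathcal B_a)\le T^{-30}$ such that, for $x\notin\mathcal A_a\cup\mathcal B_a$, the function $G_a(x_u)$ is constant on $0\le u\le\ell$ and $D_a(x)=0$.
\item[(b)] $\int D_a^2\,dm\le C/\ell$.
\item[(c)] Let $t\le T$. If $Y$ is $\cG_t$-measurable, $|Y|\le1$, and $Y=0$ unless $\|x_0\|\le T$, then
\[
\Big|\int YD_a(x_t)\,dm\Big|\le Cr^{-41/20}\int|Y|\,1_{\mathcal A_a}(x_t)\,dm+T^{-20}.
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal B_a$ consist of the points whose orbit over $[0,\ell]$ visits $\mathcal A_a$ at an integer time, while $z$ varies along it by more than $r^{0.8}$. Before and after such a visit, the motion is free until $z$ has moved by an amount of order $r$. So (\ref{LD}) gives
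\[
m(\mathcal B_a)\le C\ell^2r^2\exp(-cr^{0.1})\le T^{-30}.
\]
If $x\notin\mathcal A_a\cup\mathcal B_a$, the orbit stays in $\{|z|<r\}$ or in $\{|z|>e^3r\}$. In the first case $G_a=0$. In the second case $G_a=f(s)$ and the speeds do not change. This proves (a).

On $\mathcal A_a\setminus\mathcal B_a$ we have $|D_a|\le C|\delta z|/(r\ell)+Cr^{-2}$, where $\delta z$ is the increment of $z$ under the free motion in time $\ell$. Lemma \ref{couple} with a constant density gives $\int_{\mathcal A_a}|\delta z|^2dm\le Cr^2\ell$. This yields (b).

In (c) we may assume, by (a), that $Y$ vanishes unless $x_t\in\mathcal A_a$. The function $G_a$ is Lipschitz, so evaluating it at centers of cubes changes the integral by $O(\varepsilon T^2)$. By Proposition \ref{kick} we may then replace $x_{t+\ell}$ by $\Phi^\ell(x_t+w)$, where $w$ is the random kick. We discard the points $x_t$ within $T^{-A}$ of a wall, which have measure $O(T^{2-A})$.

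By (\ref{free}) and Proposition \ref{known}(c), under the free motion from $x_t+w$ the variable $z$ moves by at most $r^{0.8}$, except with probability $CT^{-30}$. Outside this event the true motion is the free motion. By (\ref{free}) and Proposition \ref{known}(a),
\[
\mathbb E\,\delta z=O(\ell^{0.27}),\qquad \mathbb E\,\delta z\otimes\delta z=(s_1+s_2)\ell\,\mathrm{Id}+O(\ell^{0.77}).
\]
Taylor's formula now shows that the average of $(G_a(\Phi^\ell(x_t+w))-G_a(x_t))/\ell$ over $w$ is
\[
\tfrac12(s_1+s_2)f(s)\Delta g_a(z)+O\Big(\frac{\ell^{0.27}}{\ell r}+\frac{\ell^{0.77}}{\ell r^2}+\frac{r^{2.4}}{\ell r^3}\Big).
\]
The main term is $(L_a^f-L_{a+1}^f)(x_t)$ and the error is $O(r^{-41/20})$.
\end{proof}

Fix $U=U_\rho$ with $\rho\ge1$. For $x\in U$, let $\tau_k\le\infty$ be the $k$-th return time to $U$ under $\Phi^1$, with $\tau_0=0$. For $R>\rho$ and an integer $T\in[R^3,R^4]$, put
\[
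\sigma=\sigma_R=\min\{t\in\mathbb N:\|x_t\|>R\},\qquad \zeta=\min\{\sigma,\tau_k,T\}.
\]
A given point can be written as $x_t$, with $x\in U$ and $0\le t<\tau_k(x)$, in at most $k$ ways. Hence, for $\varphi\ge0$,
\begin{equation}\label{Kac}
\int_U\sum_{t<\tau_k}\varphi(x_t)\,dm\le k\int\varphi\,dm .
\end{equation}
Taking $\varphi=1_{U_R}$, we get
\begin{equation}\label{time}
\int_U(\sigma\wedge\tau_k)\,dm\le CkR^2,\qquad m(U\cap\{\sigma\wedge\tau_k\ge T\})\le Ck/R .
\end{equation}

Part (b) of the next proposition says that escapes occur with intensity $1/\log R$ on the clock of the local time.

\begin{Proposition}\label{local}
For large $R$ the following hold, with constants independent of $\rho$ and $k\geq1$.
\begin{enumerate}
\item[(a)] If $(\log T)^{200}\le e^a\le2R$, then
\[
\int_U\Big|\sum_{t<\zeta}(L_a^f-L_{a+1}^f)(x_t)\Big|\,dm\le C\Big(m(U)+\sqrt{k\,m(U)}+ke^{-a/20}\Big).
\]
\item[(b)] Let $J$ be an integer with $\max\{(\log T)^{200},4\rho\}\le e^J\le\sqrt R$. Let $h$ be $\cG_0$-measurable with $|h|\le1$. Then
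\begin{align*}
(\log R-J)\int_{U\cap\{\sigma<\tau_k\}}h\,f(s(x_\sigma))\,dm
={}&\int_Uh\sum_{t<\zeta}L_J^f(x_t)\,dm\\
&+O\Big(ke^{-J/20}+\frac k{\log R}\Big).
\end{align*}
Moreover, $m(U\cap\{\sigma<\tau_k\})\le Ck/\log R$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $\bar G_a=\ell^{-1}\sum_{u<\ell}G_a\circ\Phi^u$, so that $|\bar G_a|\le1$. Telescoping gives
\begin{equation}\label{tele}
\sum_{t<\zeta}(L_a^f-L_{a+1}^f)(x_t)=\bar G_a(x_\zeta)-\bar G_a(x_0)-\sum_{t<\zeta}D_a(x_t).
\end{equation}
Let $\xi_t$ be $1_{\{t<\zeta\}}D_a(x_t)$, computed with $\hat x_t,\hat x_{t+\ell}$ in place of $x_t,x_{t+\ell}$. This rounding changes all the integrals below by $O(T^{-20})$. The variable $\xi_t$ is $\cG_{t+\ell}$-measurable, and $\{t<\zeta\}\in\cG_t$. Conditional expectations are taken with respect to $m$ restricted to $U$.

Apply Lemma \ref{step}(c) with $Y=1_U1_{\{t<\zeta\}}\operatorname{sign}\mathbb E(\xi_t|\cG_t)$, and sum over $t$ using (\ref{Kac}). Since $m(\mathcal A_a)\le Cr^2$, we obtain
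\begin{equation}\label{drift}
\sum_{t<T}\int_U|\mathbb E(\xi_t|\cG_t)|\,dm\le Cke^{-a/20}.
\end{equation}
The variables $\xi_t-\mathbb E(\xi_t|\cG_t)$ are orthogonal when $t$ runs over one residue class modulo $\ell$. By (\ref{Kac}) and Lemma \ref{step}(b),
\[
\int_U\Big(\sum_{t<T}\big(\xi_t-\mathbb E(\xi_t|\cG_t)\big)\Big)^2dm\le\ell\sum_{t<T}\int_U\xi_t^2\,dm\le Ck .
\]
Together with (\ref{tele}) and the Cauchy--Schwarz inequality, this proves (a).

For (b), let $b$ be the least integer with $e^b>\frac32R$. Then $L_b^f$ vanishes on $U_R$. Multiply (\ref{tele}) by $h$, integrate over $U$, and sum over $J\le a<b$. The left sides add up to $\int_Uh\sum_{t<\zeta}L_J^f(x_t)\,dm$. By (\ref{drift}), the sums of the $D_a$ contribute $O(ke^{-J/20})$.

It remains to evaluate the boundary terms. We discard the orbits that visit some $\mathcal B_a$ at an integer time up to $T$; they have measure at most $T^{-28}$. On the other orbits, Lemma \ref{step}(a) gives $\bar G_a(x_0)=0$, and also $\bar G_a(x_\zeta)=0$ if $\zeta=\tau_k$. If $\zeta=\sigma$, it gives $\bar G_a(x_\zeta)=f(s(x_\sigma))$ whenever $30e^a<R$, so
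\[
\sum_{J\le a<b}\bar G_a(x_\zeta)=(\log R-J)f(s(x_\sigma))+O(1).
\]
By (\ref{time}), the event $\{\zeta=T\}$ contributes $O(k\log R/R)$.

This proves the formula, with the additional error $O(m(U\cap\{\sigma<\tau_k\}))$. Take $f=h=1$. The integral on the right is then at most $Ck$ by (\ref{Kac}), and $J\le\frac12\log R$. Hence $m(U\cap\{\sigma<\tau_k\})\le Ck/\log R$, which also bounds the additional error.
\end{proof}

Take $k=1$ and let $R\to\infty$. The last bound and (\ref{time}) show that almost every point of each $U_\rho$ returns to $U_\rho$. Thus $\Phi^1$ is conservative, and the first return map to $U_\rho$ preserves $m$.

\section{Proof of Theorem \ref{main}}

The ergodic theorem controls the local time at a fixed level, while Proposition \ref{local}(b) involves a level that grows with $R$. In Subsection \ref{sub1} we compare the levels, construct $E$ and $\nu_x$, and prove statements 1 and 3. Statement 2 is proved in Subsection \ref{sub2}.

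\subsection{Proof of statements 1 and 3}\label{sub1}

\begin{Lemma}\label{levels}
For every large $a$ there is a function $e_a^f$ with $\int|e_a^f|\,dm\le Ce^{-a/1600}$ such that, for almost every $x$ and all $n$,
\[
\Big|\sum_{t<n}(L_a^f-L_{a+1}^f-e_a^f)(x_t)\Big|\le Ce^{a/800}.
\]
\end{Lemma}

\begin{proof}
Choose
\[
\lambda=e^{a/800},\quad \rho=e^{a+4},\quad k=\lceil e^{2a}\lambda\rceil,\quad \log R=\lambda^2,\quad T=\lceil R^3\rceil .
\]
The function $H=L_a^f-L_{a+1}^f$ is supported in $U=U_\rho$, and $|H|\le Ce^{-2a}$. Let $\mathcal S$ be the first return map to $U$. Define $e_a^f=0$ outside $U$, and on $U$ put
\[
e_a^f=\frac1k\sum_{i<k}H\circ\mathcal S^i=\frac1k\sum_{t<\tau_k}H(x_t).
\]
On $U$ we have $H-e_a^f=\Gamma-\Gamma\circ\mathcal S$ for a function $\Gamma$ with $|\Gamma|\le k\sup|H|\le C\lambda$. The sum in the lemma only involves successive visits to $U$, so it telescopes and is at most $C\lambda$ in modulus.

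The sums of $H$ up to $\tau_k$ and up to $\zeta$ are both bounded by $C\lambda$, and they agree unless $\zeta<\tau_k$. By (\ref{time}) and Proposition \ref{local}(b) with $J=a+6$, this event has measure at most $Ck/\lambda^2$. Proposition \ref{local}(a) now gives
\[
\int|e_a^f|\,dm\le C\big(\lambda^{-1}+\lambda^{-1/2}+e^{-a/20}\big)\le Ce^{-a/1600}. \qedhere
\]
\end{proof}

Fix a strictly positive $\omega\in L^1(m)$. By Hopf's ratio ergodic theorem \cite[Chapter 2]{Aa}, for every $H\in L^1(m)$ the limit
\[
\langle H\rangle=\lim_{n\to\infty}\frac{\sum_{t<n}H(x_t)}{\sum_{t<n}\omega(x_t)}
\]
exists almost everywhere and is $\Phi^1$-invariant. Moreover $\int\varphi\langle H\rangle\omega\,dm=\int\varphi H\,dm$ for every bounded $\Phi^1$-invariant $\varphi$.

The denominator tends to infinity, so Lemma \ref{levels} gives $\langle L_a^f\rangle-\langle L_{a+1}^f\rangle=\langle e_a^f\rangle$. Consequently $\langle L_a^f\rangle$ converges almost everywhere to a function $u^f$, and
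\begin{equation}\label{rate}
\int|\langle L_a^f\rangle-u^f|\,\omega\,dm\le Ce^{-a/1600}.
\end{equation}
By linearity $u^f$ is defined for every Lipschitz $f$, and $|u^f|\le u^1\sup|f|$.

Put $\tilde E=\{u^1>0\}$. Apply the Riesz representation theorem, using a countable dense set of functions $f$. For almost every $x\in\tilde E$ we obtain a probability measure $\tilde\nu_x$ on pairs of speeds, with
\[
\tilde\nu_x(f)=u^f(x)/u^1(x).
\]
Since $|s|=|v|$ is conserved, $\tilde\nu_x$ is carried by the quarter circle $|s|=|v|$.

These objects are invariant under the whole flow. Indeed, for $|t|\le1$ we have $\int|L_a^f\circ\Phi^t-L_a^f|\,dm\le Ce^{-a}$. Also $\langle H\rangle\circ\Phi^t=\langle H\circ\Phi^t\rangle/\langle\omega\circ\Phi^t\rangle$. Hence $u^f\circ\Phi^t=u^f/\langle\omega\circ\Phi^t\rangle$, where the denominator is positive and does not depend on $f$.

To return to $\cM$, write a phase point as $(x,\lambda)$ with $x\in\cM$ and $\lambda=|v|\in(1,2)$. Let $E$ be the set of $x\in\cM$ whose section $\{\lambda:(x,\lambda)\in\tilde E\}$ has positive Lebesgue measure. Let $\nu_x$ be the average, over this section, of the law of the polar angle of $s$ under $\tilde\nu_{(x,\lambda)}$. Both $E$ and $\nu_x$ are flow-invariant.

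By (\ref{rate}),
\[
\int_{\tilde E^c}L_a^1\,dm=\int_{\tilde E^c}\langle L_a^1\rangle\,\omega\,dm\le Ce^{-a/1600}.
\]
On the annulus $\frac12\le\log|z|-a\le\frac32$ we have $L_a^1\ge ce^{-2a}$. Summing over these annuli gives $m(U_R\setminus\tilde E)\le CR^{2-1/1600}$. Statement 1 follows by Fubini's theorem.

Now assume that the flow on $\cM$ is ergodic. The set $E$ is invariant and, by statement 1, not null. So it has full measure. Furthermore, $1_{\tilde E}$ and $\tilde\nu_x(f)$ depend only on $|v|$.

The integral of $\psi_a(z)$ over the configuration space converges to a positive constant as $a\to\infty$, by periodicity and because $\int_{\mathbb R^2}\psi_a=2\pi$. Hence, for bounded $\varphi$,
\begin{align*}
\int\varphi(|v|)u^f\omega\,dm&=\lim_{a\to\infty}\int\varphi(|v|)L_a^f\,dm\\
&=c\int\varphi(|v|)\,(s_1+s_2)f(s)\,\varrho(|v|)\,dv .
\end{align*}
Compare this with the same identity for the constant function $1$, using $u^f=\tilde\nu_x(f)u^1$. It follows that $\tilde\nu_x(f)$ is the average of $f$ over the velocity sphere with weight $s_1+s_2$. Lebesgue measure in $v$ induces $s_1s_2\,ds_1\,ds_2$ on the speeds. Since $\int_0^{\pi/2}(\cos\theta+\sin\theta)\cos\theta\sin\theta\,d\theta=\frac23$, statement 3 follows.

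\subsection{Proof of statement 2}\label{sub2}

Fix $U=U_\rho$, with $\rho$ so large that a contact of the disks during $[t,t+1]$ forces $x_t,x_{t+1}\in U$. Constants may now depend on $\rho$. We first find the law of the speeds at the first escape.

\begin{Lemma}\label{escape}
With $k=\lfloor y\log R\rfloor$,
\begin{equation}\label{tight}
\lim_{y\to\infty}\ \limsup_{R\to\infty}\ m\big(U\cap\tilde E\cap\{\sigma_R\ge\tau_k\}\big)=0 .
\end{equation}
Moreover, for bounded $h$ vanishing outside $U\cap\tilde E$ and for continuous $f$,
\begin{equation}\label{mark}
\lim_{R\to\infty}\int h\,f(s(x_{\sigma_R}))\,dm=\int h(x)\,\tilde\nu_x(f)\,dm(x).
\end{equation}
\end{Lemma}

\begin{proof}
We may assume that $f$ is Lipschitz and normalized as in Section 2. Fix $y$, and put $T=\lceil R^3\rceil$ and $J=\lceil400\log\log R\rceil$. Let $N_n$ be the number of integers $0\le t<n$ with $x_t\in U$. On $U$, put $\bar u^f=u^f/\langle1_U\rangle$, which is integrable. We claim that
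\begin{equation}\label{LLN}
\int_U\max_{n\le\tau_k}\Big|\sum_{t<n}L_J^f(x_t)-N_n\bar u^f\Big|\,dm=o(k).
\end{equation}

Fix a level $a$. By Lemma \ref{levels} and (\ref{Kac}), replacing $L_J^f$ by $L_a^f$ changes the left side by at most
\[
Cke^{-a/1600}+Ce^{J/800},
\]
and $e^{J/800}=O(\sqrt{\log R})=o(k)$. By (\ref{rate}), replacing $\bar u^f$ by $\langle L_a^f\rangle/\langle1_U\rangle$ changes it by at most $Cke^{-a/1600}$.

After both replacements the left side is $o(k)$. This is Birkhoff's theorem for the first return map, applied to the integrable function $\sum_{t<\tau_1}L_a^f(x_t)$. The last, incomplete excursion is dominated by an iterate of the integrable function $\sum_{t<\tau_1}|L_a^f(x_t)|$, and the maximum of $k$ such iterates is $o(k)$ in $L^1$. Letting $a\to\infty$ proves (\ref{LLN}).

Insert (\ref{LLN}) into Proposition \ref{local}(b) and divide by $\log R$. We get
\begin{equation}\label{hazard}
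\int_{U\cap\{\sigma<\tau_k\}}h\,f(s(x_\sigma))\,dm=\int_Uh\,\bar u^f\,\frac{N_\zeta}{\log R}\,dm+o(1).
\end{equation}
This holds for every bounded measurable $h$. Indeed, $\mathbb E(h|\cG_0)\to h$ almost everywhere as $T\to\infty$, and $N_\zeta/\log R\le y$.

Take $f=1$ and $h=1_{\{\bar u^1>\delta\}}$ in (\ref{hazard}). On $\{\sigma\ge\tau_k\}$ we have $N_\zeta=k$, apart from a set whose measure tends to $0$ by (\ref{time}). Therefore
\[
\limsup_{R\to\infty}m\big(U\cap\{\bar u^1>\delta\}\cap\{\sigma\ge\tau_k\}\big)\le\frac{m(U)}{\delta y}.
\]
Letting $y\to\infty$ and then $\delta\to0$ proves (\ref{tight}).

Finally, apply (\ref{hazard}) to the pair $(h,f)$ and to the pair $(h\tilde\nu_x(f),1)$. The integrals on the right are the same. Hence
\[
\int_{\{\sigma<\tau_k\}}h\,\big(f(s(x_\sigma))-\tilde\nu_x(f)\big)\,dm\to0 ,
\]
and (\ref{mark}) follows from (\ref{tight}).
\end{proof}

Let the initial law be $h\,m$, where $h$ is a bounded probability density vanishing outside $U\cap\tilde E$. Put
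\[
R=\sqrt n\,(\log n)^{-10},\qquad R'=\sqrt n\,(\log n)^{10},\qquad T=\lceil R'^3\rceil,\qquad \sigma=\sigma_R .
\]
Fix $y$ and let $k=\lfloor y\log R\rfloor$. By (\ref{tight}) we may restrict attention to $\{\sigma<\tau_k\}$, at a cost that vanishes when $n\to\infty$ and then $y\to\infty$.

Call the orbit over $[\tau_i,\tau_{i+1}]$ an {\it excursion}. By the choice of $\rho$, an excursion longer than one unit of time is a free motion. Its starting point has a law bounded by $(\sup h)\,m|_U$.

{\it The orbit before time $\sigma$ is negligible.} By (\ref{time}), $\sigma\le n(\log n)^{-18}$ with probability tending to $1$. Apply (\ref{LD}) to each of the first $k$ excursions. With probability tending to $1$, none of them moves a disk by more than $\sqrt n(\log n)^{-8}$ within time $n(\log n)^{-18}$. Since $k=O(\log n)$,
\begin{equation}\label{early}
\sigma/n\to0\qquad\text{and}\qquad\max_{u\le\sigma}|q(u)-q(0)|/\sqrt n\to0\qquad\text{in probability.}
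\end{equation}

{\it The orbit does not return to $U$ during $[\sigma,\sigma+n]$.} Apply Proposition \ref{local}(b) to a single excursion, with $f$ and the weight both equal to $1$. Do this for $R$ and for $R'$, with the same $T$ and with $J=\lceil400\log\log R\rceil$. The integral on the right is nondecreasing in the radius, and is bounded by (\ref{Kac}). Subtracting the two formulas gives
\begin{align*}
m\big(U\cap\{\sigma_R<\tau_1\le\sigma_{R'}\}\big)&\le\frac{C}{\log R-J}-\frac{C}{\log R'-J}+o\Big(\frac1{\log n}\Big)\\
&=o\Big(\frac1{\log n}\Big).
\end{align*}
So, with probability tending to $1$, each of the first $k$ excursions that reaches distance $R$ also reaches $R'$. By (\ref{LD}), with probability tending to $1$, each of them that reaches $R'$ lasts longer than $2n$. Together with (\ref{early}), this proves the assertion.

{\it The orbit after time $\sigma$.} Put ${\bf W}'_n(u)=(q(\sigma+nu)-q(\sigma))/\sqrt n$. Let $F$ be a bounded Lipschitz function on $C([0,1],\mathbb R^4)$, and define the continuous function
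\[
f(s)=\mathbb EF(\sqrt{s_1}\,\mathfrak B_1,\sqrt{s_2}\,\mathfrak B_2).
\]
Up to errors that tend to $0$, we may replace $h$ by $\mathbb E(h|\cG_0)$, and ${\bf W}'_n$ by the interpolation of the centers of the cubes visited at integer times.

For each $t\le n$, apply Proposition \ref{kick} on the event $\{\sigma=t\}\in\cG_t$, with the random kick at time $t$. We apply it both to $F({\bf W}'_n)$ and to the indicator of a return to $U$ during $(t,t+n]$. The errors add up to $O(nT^{-30})$.

The second application shows that the kicked orbit, like the true one, avoids $U$ with probability tending to $1$. When it does so, it is the free motion from $x_\sigma+w$. Now use (\ref{free}) with $\ell=n$, and Proposition \ref{known}(a). The expectation of $F$ for this free motion is $f(s(x_\sigma))+o(1)$, uniformly over points $x_\sigma$ that are not within $T^{-A}$ of a wall. The excluded points have total measure $O(nT^{2-A})$. By (\ref{mark}),
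\[
\int hF({\bf W}'_n)\,dm=\int h\,f(s(x_\sigma))\,dm+o(1)\longrightarrow\int h\,\tilde\nu_x(f)\,dm .
\]
In particular ${\bf W}'_n$ converges weakly to a continuous process. By (\ref{early}), ${\bf W}_n$ has the same limit.

Since $\rho$ can be taken arbitrarily large, approximation in total variation extends this to every probability density $h$ carried by $\tilde E$. Replacing $h$ by $h\varphi(|v|)$ shows that the convergence holds jointly with $|v|$.

Finally, let $\bf P$ be as in statement 2. Choose $x$ according to $\bf P$, and then $\lambda$ uniformly in $\{\lambda:(x,\lambda)\in\tilde E\}$. The resulting law is absolutely continuous and carried by $\tilde E$. The position of the orbit of $x$ at time $t$ is that of the orbit of $(x,\lambda)$ at time $t/\lambda\le t$. This change of time turns the limiting speeds $(\lambda\cos\Theta,\lambda\sin\Theta)$ into $(\cos\Theta,\sin\Theta)$. By the definition of $\nu_x$, the law of $\Theta$ is $\int\nu_x\,d{\bf P}(x)$. This completes the proof of Theorem \ref{main}.

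\end{document}
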